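\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Creation of blenders of any dimension]{Creation of blenders of any dimension by smooth conservative perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that a horseshoe of a $C^r$ conservative diffeomorphism, $2\le r\le\infty$, carries an ergodic measure whose entropy exceeds the sum of its $d$ smallest positive Lyapunov exponents. We show that a $C^r$-small conservative perturbation creates a $d$-dimensional blender. Conversely, every such blender carries such a measure.
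\end{abstract}

%------------------------------------------------
\section{Introduction}
%------------------------------------------------

Proofs of robust transitivity and of stable ergodicity rest on persistent intersections of invariant manifolds. Beyond uniform hyperbolicity these manifolds are often too small to be transverse, and the missing dimensions have to be found elsewhere.

C. Bonatti and L. D\'{\i}az \cite{BD96} found them in blenders. A blender is a horseshoe whose stable set behaves like a manifold of larger dimension. We call the number $d$ of dimensions gained the \emph{dimension} of the blender. Blenders with $d=1$ arise from co-index one cycles, by $C^1$-perturbation \cite{BD08} and, as D. Li and D. Turaev proved, by $C^r$-perturbation \cite{LT}.

The conservative setting was treated by F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi and R. Ures \cite{RHRHTU1}. If $f$ has hyperbolic periodic points $p$ and $q$ of indices $u+1$ and $u$, they obtain a conservative $C^1$-perturbation with a one-dimensional $cu$-blender associated to $p$. This was a key step towards the $C^1$-density of stable ergodicity for two-dimensional center bundles \cite{RHRHTU2}.

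Entropy is a second source of blenders. C. G. Moreira and W. Silva \cite{MS} created blenders with $d=1$, in the space of all $C^r$ diffeomorphisms, from horseshoes of upper stable dimension larger than one. A. Avila, S. Crovisier and A. Wilkinson \cite[Theorem C]{ACW} reached every $d$, conservatively, under two strong hypotheses. The horseshoe must be affine with constant linear part. Its entropy must exceed the sum of \emph{all} its positive exponents minus $\chi_1/2r$, where $\chi_1$ is the smallest of them. Since horseshoes can be made affine only by $C^1$-perturbations, this gives a $C^1$ result for general diffeomorphisms.

Here we determine exactly when a blender can be created, in any dimension and any $C^r$ topology. Let $p$ be a hyperbolic periodic point of index $u+d$, with $u,d\ge1$. We say that $p$ satisfies \emph{condition $(E_d)$} if some horseshoe containing $p$ carries an ergodic measure $\mu$ whose positive exponents $\chi_1\le\dots\le\chi_{u+d}$ satisfy
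\[
h(\mu)>\chi_1+\dots+\chi_d .
\]

\begin{theorem}\label{main}
Let $f$ be a $C^r$ diffeomorphism, $2\le r\le\infty$, preserving a smooth volume $m$. Let $p$ be a hyperbolic periodic point of index $u+d$, with $u,d\geq 1$.
\begin{enumerate}
\item If $p$ satisfies $(E_d)$, then $f$ is a $C^r$-limit of $C^r$ diffeomorphisms which preserve $m$ and have a $d$-dimensional $cu$-blender associated to the continuation of $p$.
\item If $f$ has a $d$-dimensional $cu$-blender associated to $p$, then $p$ satisfies $(E_d)$.
\end{enumerate}
\end{theorem}

Thus the conservative diffeomorphisms with such a blender form an open and $C^r$-dense subset of those satisfying $(E_d)$. Compared with \cite{RHRHTU1}, the perturbation is $C^r$-small, the dimension $d$ is arbitrary, and the second periodic point is replaced by the weakest possible hypothesis. In these terms, the theorem of \cite{RHRHTU1} says that the presence of $q$ puts $f$ in the $C^1$-closure of $(E_1)$. Compared with \cite{ACW}, no linearity is needed, and the entropy threshold is optimal and independent of $r$. The theorem also gives a form, for horseshoes of diffeomorphisms, of the entropy criterion conjectured by P. Berger for local diffeomorphisms. See \cite{Bi} for that conjecture and for a measurable version of it on surfaces.

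Pesin's formula makes the entropy condition automatic for volume. We obtain the superblenders of \cite{ACW} by $C^r$-perturbation.

\begin{corollary}\label{cor.super}
Let $f$ be a $C^r$ conservative diffeomorphism, $2\le r\le\infty$, with nonzero Lyapunov exponents on a set of positive volume. Then $f$ is a $C^r$-limit of conservative diffeomorphisms having a horseshoe which is a $d$-dimensional $cu$-blender for all $1\le d<\dim E^u$ and a $d$-dimensional $cs$-blender for all $1\le d<\dim E^s$.
\end{corollary}

This yields a case of the Pugh--Shub Conjecture in the $C^r$ topology, without the center bunching assumption of \cite{BW}. As in \cite{ACW}, we call $f$ \emph{non-uniformly Anosov} if it has a dominated splitting $TM=E^-\oplus E^+$ such that, almost everywhere, the exponents are negative on $E^-$ and positive on $E^+$.

\begin{corollary}\label{cor.erg}
Let $f$ be a $C^r$ conservative diffeomorphism, $2\le r\le\infty$, which is partially hyperbolic, stably accessible and non-uniformly Anosov. Then $f$ is a $C^r$-limit of stably ergodic diffeomorphisms.
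\end{corollary}

One question is left open. We do not prove that the mere existence of $q$ puts $f$ in the $C^r$-closure of $(E_1)$ when $r\ge2$. That would in particular create homoclinic points of $p$ by $C^r$-perturbation, which is an open problem.

%------------------------------------------------
\section{Sketch of the proof}
%------------------------------------------------

Definitions are collected in Section \ref{s.prelim}. Most of the work concerns one horseshoe $\Lambda$ with a dominated splitting $E^s\oplus E^c\oplus E^{uu}$, where $E^c$ is expanding and $\dim E^c=d$. We call this a \emph{$d$-splitting}. The relevant quantity is the \emph{central pressure}
\[
P^c(\Lambda)=\sup_\mu\Big(h(\mu)-\int\log\Jac^c\,d\mu\Big),\qquad \Jac^c=|\det Df|_{E^c}|,
\]
where $\mu$ ranges over the ergodic measures on $\Lambda$. In the next two theorems $f$ need not be conservative.

\begin{theorem}\label{t.creation}
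Let $\Lambda$ be a horseshoe of a $C^1$ diffeomorphism $f$, with a $d$-splitting and $P^c(\Lambda)>0$. There are $C^\infty$ diffeomorphisms $\varphi$ preserving $m$, arbitrarily $C^\infty$-close to the identity, such that the continuation of $\Lambda$ for $f\circ\varphi$ is a $d$-dimensional $cu$-blender.
\end{theorem}

\begin{theorem}\label{t.necessity}
If $\Lambda$ is a $d$-dimensional $cu$-blender of a $C^1$ diffeomorphism $f$, then $P^c(\Lambda)\ge0$. If $f$ is $C^2$, then $P^c(\Lambda)>0$.
\end{theorem}

To prove Theorem \ref{t.creation} we look for a family of $u$-disks, each of which has an iterate containing a disk well inside the family. This is the recurrent compact criterion of \cite{MY,MS}; see also \cite{BBD}. From \cite{MY,MS} we also take the plan of using two perturbations. The first gives a Marstrand-type estimate, and the second, which is random, turns that estimate into a covering. Random translations were applied to self-affine sets in \cite{JPS}.

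Three points allow us to treat a center which is neither linear nor conformal. First, we estimate only the volume of certain sets of central translations, never their shape. Second, each position in an itinerary has its own alphabet, so each random parameter acts only once. Many disjoint copies of these alphabets give the Marstrand estimate for all relevant disks simultaneously. Third, the excess of entropy provides a disk with many well separated ways of entering the horseshoe, which we call \emph{gates}. At the gates we place independent translations, small in the $C^r$ topology, which the dynamics then enlarges to unit size. All the losses that depend on $r$ are absorbed by a long enough itinerary.

The local model is built in Section \ref{s.model} and the family of disks in Section \ref{s.family}. Theorems \ref{t.creation} and \ref{t.necessity} are proved in Sections \ref{s.creation} and \ref{s.necessity}. The results of the Introduction are deduced in Section \ref{s.main}.

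%------------------------------------------------
\section{Preliminaries}\label{s.prelim}
%------------------------------------------------

Throughout, $M$ is a closed connected manifold of dimension $n$, and $m$ is a smooth volume on it.

\subsection{Definitions}
A \emph{horseshoe} is an infinite, totally disconnected, transitive, locally maximal hyperbolic set. It is conjugate to an irreducible subshift of finite type. Its \emph{index} is the dimension of its unstable bundle. We write $\Lambda_g$ for its continuation. Local invariant manifolds have a fixed small size. A forward orbit of $g$ which stays close enough to $\Lambda$ lies in $W^s_{loc}(\Lambda_g)$, for all $g$ in a $C^1$-neighborhood of $f$.

In a $d$-splitting, $E^s$ is the stable bundle and $E^c\oplus E^{uu}$ is the unstable bundle. We put $s=\dim E^s$ and $u=\dim E^{uu}\ge1$. For an ergodic measure, $\int\log\Jac^c\,d\mu=\chi_1+\dots+\chi_d$. A $d$-splitting persists under $C^1$-perturbations, and $P^c(\Lambda_g)$ is continuous in $g$.

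\begin{definition}[Blender]\label{d.blender}
A horseshoe $\Lambda$ with a $d$-splitting is a \emph{$d$-dimensional $cu$-blender} if there are $\xi\in\Lambda$ and a compact $u$-disk $D\subset W^{uu}_{loc}(\xi)$ with the following property: every disk $C^1$-close to $D$ meets $W^s_{loc}(\Lambda_g)$, for every $g$ which is $C^1$-close to $f$.

The blender is \emph{associated to $p$} if some horseshoe contains both $\Lambda$ and $p$. A \emph{$cs$-blender} is a $cu$-blender of $f^{-1}$.
\end{definition}

This is a $C^1$-open property, and it is essentially the definition used in \cite{ACW}.

\begin{remark}
Consider a $(u+d)$-dimensional strip, almost tangent to $E^c\oplus E^{uu}$, whose interior contains a disk close to $D$. It meets $W^s(\Lambda_g)$ transversely, and hence also the stable manifold of the orbit of $p_g$. For $d=1$ this is the property which defines a blender in \cite{RHRHTU1}.
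\end{remark}

\subsection{Preliminary results}
We use Katok's horseshoe theorem in the following form.

\begin{theorem}[\cite{K}, {\cite[Theorem 3.3]{ACW}}]\label{t.katok}
Let $\mu$ be an ergodic hyperbolic measure of a $C^2$ diffeomorphism $f$, with $h(\mu)>0$, and let $\eps>0$. There is a horseshoe $\Lambda$, $\eps$-close to the support of $\mu$, with $h_{top}(\Lambda)>h(\mu)-\eps$ and with the following property. It has a dominated splitting with one bundle for each exponent $\chi$ of $\mu$, of dimension the multiplicity of $\chi$. For some $j\geq 1$, all unit vectors $v$ of that bundle satisfy $e^{(\chi-\eps)j}\le\|Df^jv\|\le e^{(\chi+\eps)j}$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.2]{ACW}}]\label{t.diag}
Let $\Lambda$ be a horseshoe of a $C^r$ conservative diffeomorphism $f$, and let $\eps>0$. Arbitrarily $C^r$-close to $f$ there is a conservative diffeomorphism with a horseshoe which is $\eps$-close to $\Lambda$, has entropy larger than $h_{top}(\Lambda)-\eps$, and has a dominated splitting into one-dimensional bundles.
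\end{theorem}

The conclusion is $C^1$-open. So the case $r=\infty$ follows from the case of large finite $r$ and Zehnder's smoothing theorem \cite{Z}.

The last two results are needed only for Corollary \ref{cor.erg}. For a hyperbolic periodic point $p$, let $\Lambda^u(p)$ be the set of points whose Pesin unstable manifold meets the stable manifold of the orbit of $p$ transversely. Define $\Lambda^s(p)$ symmetrically.

\begin{theorem}[{\cite[Theorem A]{RHRHTU2}}]\label{t.criterion}
Let $f$ be $C^2$ and conservative. If $\Lambda^u(p)$ and $\Lambda^s(p)$ have positive volume, then they coincide almost everywhere and $f$ is ergodic on them.
\end{theorem}

\begin{theorem}[Brin; see \cite{BDP}]\label{t.brin}
Almost every orbit of an accessible, conservative, partially hyperbolic $C^2$ diffeomorphism is dense.
\end{theorem}

%------------------------------------------------
\section{Creation of a local model}\label{s.model}
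%------------------------------------------------

In this section $f$ is $C^1$ and $\Lambda$ is a horseshoe with a $d$-splitting.

\subsection{Steps and disks}
Write $\R^n=\R^s\times\R^d\times\R^u$, with coordinates $(x,y,z)$ and norm $\max(|x|,|y|,|z|)$. We identify $t\in\R^d$ with $(0,t,0)$. The closed ball of radius $\theta$ about the origin of $\R^n$ is denoted by $\BB(\theta)$, and closed balls of $\R^d$ by $B(y,\theta)$.

Fix a metric adapted to the splitting \cite{G}. Since $\Lambda$ is totally disconnected, we may identify a neighborhood of it with an open subset of $\R^n$ on which $m$ is Lebesgue measure. For the same reason there is a continuous family of linear maps $I_\xi$, $\xi\in\Lambda$, sending the three factors of $\R^n$ isometrically onto $E^s_\xi$, $E^c_\xi$ and $E^{uu}_\xi$. The maps $L_\xi=I_{f(\xi)}^{-1}Df(\xi)I_\xi$ have the form $L^s\oplus L^c\oplus L^u$, and for some $\tau\in(0,1)$
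\[
\|L^s\|\le\tau^2,\qquad \|(L^c)^{-1}\|\le\tau^2,\qquad \|L^c\|\,\|(L^u)^{-1}\|\le\tau^2 .
\]

A \emph{$\delta$-step} is a map $F=L_\xi+\psi$ of $\R^n$, where $\psi$ is $C^1$ and $|\psi|,\|D\psi\|\le\delta$ everywhere. We call $L_\xi$ its linear part. We always take $\delta$ small, so steps are diffeomorphisms. Fix $\Theta\ge\max(\tau^{-1},\sup\|L^c\|+1)$ which is a Lipschitz constant for $f$, for all steps, and for their inverses.

For $R>0$ define charts $\phi_\xi(v)=\xi+RI_\xi v$.

\begin{lemma}\label{l.charts}
Given $\delta$, for every small enough $R$ there is $\rho>0$ with the following property. If $\xi,\xi'\in\Lambda$ and $f(\xi)$ is $\rho$-close to $\xi'$, then $\phi_{\xi'}^{-1}\circ f\circ\phi_\xi$ coincides on $\BB(2)$ with a $(\delta/2)$-step whose linear part is $L_\xi$.
\end{lemma}

\begin{proof}
As $R\to0$ and $\rho/R\to0$, the difference $\phi_{\xi'}^{-1}f\phi_\xi-L_\xi$ tends to zero in $C^1(\BB(3))$, uniformly in $\xi$ and $\xi'$. Multiply it by a fixed cut-off function.
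\end{proof}

For small $\delta$, the following facts are immediate from the inequalities above. The cones
\[
\cC^u=\{2\max(|x|,|y|)\le|z|\},\qquad \cC^{cu}=\{2|x|\le\max(|y|,|z|)\}
\]
are forward invariant under steps. The cones
\[
\cC^s=\{2\max(|y|,|z|)\le|x|\},\qquad \cC^{cs}=\{2|z|\le\max(|x|,|y|)\}
\]
are backward invariant. This holds for tangent vectors and also for differences of points. Moreover, for $\theta\ge1/10$,
\begin{equation}\label{e.slabs}
\begin{gathered}
\{|x|\le\theta\}\text{ is forward invariant,}\\
\{|y|\le\theta\}\text{ and }\{|z|\le\theta\}\text{ are backward invariant.}
\end{gathered}
\end{equation}

In the model, a \emph{disk} is the graph of a $C^1$ map $\gamma:\R^u\to\R^s\times\R^d$ with $\|D\gamma\|\le1/2$, contained in $\{|x|\le1\}$. If $D$ is a disk, so is $D+t$ for every $t\in\R^d$. The image of a disk under a step is a disk of slope at most $\tau/2$, contained in $\{|x|\le\tau\}$.

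The \emph{position} $\pi(D)\in\R^d$ is the $y$-coordinate of the point of $D$ with $z=0$. We put $\dist(D,D')=\sup_{|z|\le1}|\gamma(z)-\gamma'(z)|$. By \eqref{e.slabs}, any two steps $F,F'$ satisfy
\begin{equation}\label{e.lip}
\dist(FD,F'D')\le2\Theta\big(\dist(D,D')+\|F-F'\|_{C^0}\big).
\end{equation}

In the next two lemmas, $G=F_j\circ\dots\circ F_1$ is a composition of $\delta$-steps with linear parts $L_1,\dots,L_j$.

\begin{lemma}\label{l.jac}
For every disk $D$, the map $\Pi(t)=\pi(G(D+t))$ is a diffeomorphism of $\R^d$. It satisfies $\|D\Pi^{-1}\|\le2\tau^j$ and
\[
2^{-d}e^{-2d\delta j}\le\frac{|\det D\Pi|}{\prod_i|\det L_i^c|}\le2^de^{2d\delta j}.
\]
\end{lemma}

\begin{proof}
Let $P(t)$ be the point of $D+t$ whose image under $G$ has $z=0$. It is $C^1$ in $t$ by the implicit function theorem. Given $\dot t\in\R^d$, let $v_0=DP(t)\dot t$, and let $v_i=(x_i,y_i,z_i)$ be its successive images. Thus $y_j=D\Pi(t)\dot t$.

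Since $z_j=0$, all the $v_i$ lie in $\cC^{cs}$. Since $|x_0|\le|z_0|/2$, they all lie in $\cC^{cu}$. Therefore $|x_i|,|z_i|\le|y_i|/2$. It follows that
\[
|y_0-\dot t|\le|z_0|/2\le|y_0|/4,\qquad |y_i-L_i^cy_{i-1}|\le\delta|y_{i-1}| .
\]
So the linear map $\dot t\mapsto y_0$ and its inverse have norm at most $2$, and $y_i=L^c_i(\mathrm{Id}+E_i)y_{i-1}$ with $\|E_i\|\le\delta$. This gives both estimates. A local diffeomorphism of $\R^d$ whose derivative has uniformly bounded inverse is a global diffeomorphism.
\end{proof}

The second lemma says that a long past and a position nearly determine a disk.

\begin{lemma}\label{l.shape}
There are $c,C_0>0$, depending only on $\tau$ and $\Theta$, such that for all disks $D,D'$
\[
|\pi(GD)-\pi(GD')|\le\Theta^{-j}\quad\Longrightarrow\quad\dist(GD,GD')\le C_0e^{-cj}.
\]
\end{lemma}

\begin{proof}
Let $P_i(z)$ and $P_i'(z)$, $0\le i\le j$, be the orbits which end at the points of $GD$ and $GD'$ with last coordinate $z$. Put $v_i(z)=P_i(z)-P'_i(z)$.

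We first show that $|v_i(0)|\le2\tau^i$. If $v_j(0)\in\cC^s$, then all the $v_i(0)$ lie in $\cC^s$. They are contracted by $\tau$ at each step, and $|v_0(0)|\le2$. If $v_j(0)\notin\cC^s$, then $|v_j(0)|\le2\Theta^{-j}$, so $|v_i(0)|\le2\Theta^{-i}\le2\tau^i$.

Now let $|z|\le1$. All the $v_i(z)$ lie in $\cC^{cs}$, so the $i$-th step expands them by at most $a_i=\|L_i^c\|+\delta\le\Theta$. The differences $P_i(z)-P_i(0)$ and $P'_i(z)-P'_i(0)$ lie in $\cC^u$. The $i$-th step expands them by at least $b_i=\|(L_i^u)^{-1}\|^{-1}-\delta\geq a_i/\tau$, and their final norm is at most $1$. Hence, for every $i$,
\[
|v_j(z)|\le\Big(\prod_{l>i}a_l\Big)\Big(2\tau^i+2\prod_{l>i}b_l^{-1}\Big)\le2\Theta^{j-i}\tau^i+2\tau^{j-i}.
\]
Take $j-i=\lceil c'j\rceil$, where $c'\in(0,1)$ satisfies $\Theta^{c'}\tau^{1-c'}<1$.
\end{proof}

\subsection{Loops}
Assume now that $P^c(\Lambda)>0$. Fix an ergodic measure $\mu$ on $\Lambda$ and $\kappa>0$ such that
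\[
h(\mu)=\lambda+4\kappa,\qquad\text{where }\lambda=\int\log\Jac^c\,d\mu>0 .
\]

\begin{lemma}\label{l.loops}
Given $\delta>0$, there are $\xi_*\in\Lambda$ and $\rho_0>0$ with the following property. For arbitrarily large $b$ there is a set $\cA\subset\Lambda$ of $\lceil e^{(\lambda+2\kappa)b}\rceil$ points of period $b$, contained in any prescribed neighborhood of $\xi_*$, such that:
\begin{enumerate}
\item $f^i(a)$ is at distance at least $\rho_0$ from $\xi_*$, for $a\in\cA$ and $0<i<b$;
\item if $a\ne a'$, then $f^i(a)$ and $f^i(a')$ are at distance at least $\rho_0$ for some $0\le i<b$;
\item $\big|\sum_{i<b}\log\Jac^c(f^i(a))-\lambda b\big|\le2\delta b$ for $a\in\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\Lambda$ with an irreducible subshift of finite type. Apply the Shannon--McMillan--Breiman and Birkhoff theorems to $\mu$, and complete the typical words by connecting words of bounded length. For some large $\ell$ we get a set $\mathcal W$ of $\lceil e^{(\lambda+3\kappa)\ell}\rceil$ words of length $\ell$ which can be freely concatenated. On their cylinders, the Birkhoff sums of length $\ell$ of $\log\Jac^c$ are within $\delta\ell$ of $\lambda\ell$.

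The subshift $\Lambda'$ generated by $\mathcal W$ has entropy less than $h(\mu)$, so $\Lambda'\neq\Lambda$. Choose a cylinder $Z$ disjoint from $\Lambda'$, and a word $w_0\in\mathcal W$. Take a sequence which visits $Z$ and whose two tails are repetitions of $w_0$. Delete the part between its first and its last visit to $Z$. We obtain a point
\[
\xi_*=\cdots w_0w_0\,\mathfrak p\,.\,\mathfrak q\,w_0w_0\cdots
\]
which visits $Z$ only at time zero. Consider the periodic points obtained by repeating
\[
\mathfrak q\,w_0^{j_0}\,w_1\cdots w_j\,w_0^{j_0}\,\mathfrak p,\qquad w_1,\dots,w_j\in\mathcal W,
\]
and let $b$ be the length of this word. If $j_0$ is large, these points are close to $\xi_*$ and visit $Z$ only at the multiples of $b$. This gives (1) and (2), with $\rho_0$ depending only on $\xi_*$, $Z$ and the coding. Fix $j_0$ and let $j\to\infty$. Then (3) holds, and there are more than $e^{(\lambda+2\kappa)b}$ such points.
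\end{proof}

%------------------------------------------------
\section{Creation of a recurrent family of disks}\label{s.family}
%------------------------------------------------

We keep the assumption $P^c(\Lambda)>0$ and fix an integer $r\ge1$.

\subsection{Choice of constants}
Put
\[
A=1+\log(2\Theta),\qquad \eta=\tfrac12\min(c,\log\tau^{-1})<A,\qquad K=(r+2)A .
\]
Choose successively positive integers $k_1,\dots,k_6$ such that, with $k=k_1+k_2+k_3+k_4$,
\begin{equation}\label{e.const}
\begin{aligned}
\kappa k_1/2&\ge Kd+2, &\qquad \eta k_2&\ge Kk_1+1,\\
\eta k_3&\ge A(k_1+k_2)+1, & \kappa k_4&\ge(Ad+\lambda)k_3+1,\\
\eta k_5&\ge A(k+k_3)+2, & \kappa k_6/4&>(\lambda+2\kappa)(k_1+k_2+k_5).
\end{aligned}
\end{equation}
Next choose $\delta$ so small that $\eps=(2d+3)\delta$ satisfies $\eps\le\kappa/4$ and $10\eps k\le1$. Lemma \ref{l.loops} gives $\xi_*$ and $\rho_0$. Take $R$ and $\rho$ from Lemma \ref{l.charts}, with $R$ so small that the sets $\phi_\xi(\BB(3))$ have diameter less than $\rho_0/10$ and less than the size of local manifolds. We also ask that forward orbits contained in these sets lie in the local stable set, for all diffeomorphisms near $f$.

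Finally take $\cA$ very close to $\xi_*$, with $b$ large, and put
\[
N=e^b,\qquad \zeta=N^{-\eta k_3},\qquad \sigma=N^{-A(k+k_3)-1}<\zeta/2 .
\]
From now on only $b$ varies, and all statements are for $b$ large enough. The letter $C$ denotes constants independent of $b$.

For $a\in\cA$, apply Lemma \ref{l.charts} along the pseudo-orbit
\[
\xi_*,\ f(a),\ \dots,\ f^{b-1}(a),\ \xi_* .
\]
Let $F_a$ be the composition of the resulting $b$ steps. For a word $w=a_1\cdots a_l$, let $F_w=F_{a_l}\circ\dots\circ F_{a_1}$. Let $V_w$ be the set of points whose orbit under the steps of $F_w$ stays in $\BB(2)$. Such orbits are orbits of $f$, read in charts.

An \emph{itinerary of length $l$} is a composition of $l$ maps $v\mapsto F_a(v+t)$, where $a\in\cA$, $t\in\R^d$ and $|t|\le N^{-1}$. We absorb each translation into the step that follows it, which remains a $(3\delta/4)$-step. Let $G$ be an itinerary of length $l\geq 1$, and let $D,D'$ be disks. By \eqref{e.lip} and Lemmas \ref{l.jac}--\ref{l.loops}:
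\begin{enumerate}
\item[(a)] Suppose $G'$ has the same letters as $G$, their translations differ by at most $\theta$, and $\dist(D,D')\le\theta$. Then $\dist(GD,G'D')\le N^{Al}\theta$.
\item[(b)] The map $t\mapsto\pi(G(D+t))$ is a diffeomorphism with $N^{-\eta l}$-Lipschitz inverse. Its Jacobian lies between $N^{(\lambda-\eps)l}$ and $N^{(\lambda+\eps)l}$.
\item[(c)] If $|\pi(GD)-\pi(GD')|\le N^{-Al}$, then $\dist(GD,GD')\le N^{-\eta l}$.
\item[(d)] If $w\ne w'$ are words of length $l$, then $V_w$ and $V_{w'}$ are at distance at least $N^{-Al}$.
\end{enumerate}
For (d), note that the corresponding orbits of $f$ are $\rho_0/2$ apart at some time smaller than $bl$.

Put $\nu=\lceil N^{\lambda+\kappa}\rceil$. Inside $\cA$ choose pairwise disjoint alphabets, each with $\nu$ elements:
\[
\cA_i\quad(1\le i\le k_6),\qquad \cB_i^j\quad(1\le i\le k_4,\ 1\le j\le b^2).
\]

\subsection{Gates}

\begin{lemma}\label{l.gates}
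There are an integer $l_0\ge k_5$, a word $w_*\in\cA_1\times\dots\times\cA_{l_0}$ and a disk $D_*$ such that $D_0=F_{w_*}(D_*)$ has the following properties.
\begin{enumerate}
\item $|\pi(D_0)|\le1/5$.
\item There are at least $N^{Kd+2}$ words $\alpha\in\cA_{l_0+1}\times\dots\times\cA_{l_0+k_1}$, each with a continuation $\alpha'\in\cA_{l_0+k_1+1}\times\dots\times\cA_{l_0+k_1+k_2}$ such that $|\pi(F_{\alpha\alpha'}D_0)|\le1/5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D=\{x=0,\ y=0\}$. For $w\in\cA_1\times\dots\times\cA_{k_6}$, consider the set of $t$ such that $|\pi(F_w(D+t))|\le1/10$. By \eqref{e.slabs} it lies in $B(0,1/10)$. By (b) it fills a proportion at least $N^{-(\lambda+\eps)k_6}$ of that ball. So some $t$ belongs to at least $N^{3\kappa k_6/4}$ of these sets. Put $D_*=D+t$.

Call a word \emph{surviving} if it is an initial segment of one of the corresponding words $w$. By \eqref{e.slabs} and the bound on slopes, $|\pi(F_{w'}D_*)|\le1/5$ for every surviving $w'$.

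Suppose that every surviving word of length between $k_5$ and $k_6-k_1-k_2$ has fewer than $N^{\kappa k_1/2}$ surviving extensions by $k_1$ letters. Then the number of surviving words of length $k_6$ is at most $\nu^{k_1+k_2+k_5}N^{\kappa k_6/2}$. By \eqref{e.const} this is less than $N^{3\kappa k_6/4}$, a contradiction.

So some surviving $w_*$ in that range of lengths has at least $N^{\kappa k_1/2}\ge N^{Kd+2}$ surviving extensions $w_*\alpha$. Each of them has a surviving extension $w_*\alpha\alpha'$.
\end{proof}

We call these words $\alpha$ the \emph{gates}, and we fix one continuation $\alpha'$ for each. Let $e$ be the word formed by the last $k_3$ letters of $w_*$. For each gate put
\[
T_\alpha=\{t:\ |\pi(F_{\alpha\alpha'}(D_0+t))|\le2\}.
\]
This set contains $0$. By (b) and \eqref{e.const},
\begin{equation}\label{e.T}
T_\alpha\subset B(0,N^{-Kk_1}),\qquad 0<\Leb(T_\alpha)\le CN^{-(\lambda-\eps)(k_1+k_2)} .
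\end{equation}

\subsection{A finite net}
A disk is \emph{deep} if it is the image of a disk under an itinerary of length $k_5$. The disk $D_0$ is deep, and so is the image of a deep disk under any itinerary. Let $\mathcal K$ be the set of deep disks within $3\zeta$ of $D_0$.

\begin{lemma}\label{l.net}
There is a $\sigma$-dense subset $\mathcal N\subset\mathcal K$ with at most $N^C$ elements.
\end{lemma}

\begin{proof}
Write each element of $\mathcal K$ as $GD$, with $G$ of length $k_5$. Classify the elements by the letters of $G$, and by the translations of $G$ and the position $\pi(GD)$ up to precision $N^{-2Ak_5-1}$. There are at most $N^C$ classes.

Let $GD$ and $G'D'$ be in the same class. By (a), $\dist(G'D',GD')\le N^{-Ak_5-1}$. Hence $|\pi(GD)-\pi(GD')|\le N^{-Ak_5}$, and (c) gives
\[
\dist(GD,G'D')\le2N^{-\eta k_5}\le\sigma .
\]
Pick one disk in each class.
\end{proof}

\subsection{The first perturbation}
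Attach a vector $\omega_a\in B(0,N^{-K})$ to each letter $a$ of the alphabets $\cB^j_i$. For $w\in\cB^j=\cB_1^j\times\dots\times\cB_{k_4}^j$, let $F_w^\omega$ be the itinerary with letters $w$ in which each $a$ is preceded by the translation $\omega_a$. Put
\[
Q=B\big(\pi(D_0),\tfrac12N^{-Ak_3}\big)\subset B(0,1).
\]
For $D\in\mathcal N$ and a gate $\alpha$, define
\[
T(D,\alpha,w)=\{t:\ \pi\big(F_eF^\omega_wF_{\alpha\alpha'}(D+t)\big)\in Q\}.
\]

This set is contained in $T_\alpha$. Indeed, if $t$ belongs to it, then \eqref{e.slabs} gives $|\pi(F_{\alpha\alpha'}(D+t))|\le3/2$. By (a), replacing $D$ by $D_0$ changes this position by at most $3\zeta N^{A(k_1+k_2)}\le3/N$.

\begin{lemma}\label{l.marstrand}
The vectors $\omega_a$ can be chosen so that, for every $D\in\mathcal N$ and every gate $\alpha$,
\[
\Leb\Big(\bigcup_j\bigcup_{w\in\cB^j}T(D,\alpha,w)\Big)\ge N^{-Kd-1}\Leb(T_\alpha).
\]
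\end{lemma}

\begin{proof}
Choose the $\omega_a$ independently and uniformly in $B(0,N^{-K})$. Fix $D$, $\alpha$ and $j$. Write $T(w)=T(D,\alpha,w)$, and let $S=\sum_{w\in\cB^j}\mathbf 1_{T(w)}$. Put
\[
\Sigma=\nu^{k_4}N^{-\lambda(k_3+k_4)}\Leb(Q),\qquad I=\Sigma N^{-\lambda(k_1+k_2)} .
\]
By \eqref{e.const}, $\Sigma\ge1$. By (b), for every $\omega$,
\begin{equation}\label{e.first}
IN^{-\eps k}\le\int S\,dt\le IN^{\eps k}.
\end{equation}

Let $w\ne w'$ first differ at position $i$, and put $l=k_4-i+1$. The letter $w'_i$ does not occur in $w$, and it occurs only once in $w'$. Fix $t$ and all the vectors except $\omega_{w'_i}$. This determines whether $t\in T(w)$. It also determines the disk $D'$ reached along $w'$ just before the letter $w'_i$. The condition $t\in T(w')$ reads
\[
\pi\big(G(D'+\omega_{w'_i})\big)\in Q,
\]
where $G$ is a fixed itinerary of length $l+k_3$. By (b), its conditional probability is at most
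\[
CN^{Kd}\,\Leb(Q)\,N^{-(\lambda-\eps)(l+k_3)} .
\]
Given $w$ and $i$, there are at most $\nu^l$ such words $w'$, and $(\nu N^{-\lambda})^l\le(\nu N^{-\lambda})^{k_4}$. Summing over $w'$, $i$ and $w$, and integrating in $t$, we get
\[
\mathbb E\int S^2dt\le\big(1+C\Sigma N^{Kd+\eps k}\big)\,\mathbb E\int S\,dt\le CI\Sigma N^{Kd+2\eps k}.
\]

With probability at least $1/2$, the integral $\int S^2dt$ is at most twice this bound. In that event the Cauchy--Schwarz inequality, \eqref{e.first} and \eqref{e.T} give
\[
\Leb\{S>0\}\ge\frac{(\int S\,dt)^2}{\int S^2dt}\ge C^{-1}N^{-\lambda(k_1+k_2)-Kd-4\eps k}\ge N^{-Kd-1}\Leb(T_\alpha).
\]
The last inequality uses $10\eps k\le1$.

The events corresponding to the $b^2$ values of $j$ are independent. So the conclusion fails for a given pair $(D,\alpha)$ with probability at most $2^{-b^2}$. There are at most $N^C=e^{Cb}$ pairs, and $e^{Cb}2^{-b^2}<1$.
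\end{proof}

\subsection{The second perturbation}
Fix the $\omega_a$ as in Lemma \ref{l.marstrand}. Given vectors $t_\alpha\in T_\alpha$, let $\mathcal I$ be the finite set of itineraries
\[
v\mapsto F_eF_w^\omega F_{\alpha\alpha'}(v+t_\alpha),\qquad \alpha\text{ a gate},\quad w\in\textstyle\bigcup_j\cB^j .
\]
They all have length $k$.

\begin{proposition}\label{p.recurrent}
The vectors $t_\alpha\in T_\alpha$ can be chosen so that the following holds. If a disk $D$ is within $2\zeta$ of $D_0$ and within $\sigma$ of some deep disk, then $\dist(GD,D_0)\le\zeta$ for some $G\in\mathcal I$.
\end{proposition}

\begin{proof}
Choose the $t_\alpha$ independently and uniformly in the sets $T_\alpha$, and let $\bar D\in\mathcal N$. By Lemmas \ref{l.gates} and \ref{l.marstrand}, the probability that no $G\in\mathcal I$ satisfies $\pi(G\bar D)\in Q$ is at most
\[
(1-N^{-Kd-1})^{N^{Kd+2}}\le e^{-N}.
\]
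Since $N^Ce^{-N}<1$, we can fix the $t_\alpha$ so that such a $G$ exists for every $\bar D\in\mathcal N$.

Let $D$ be as in the statement. The deep disk near $D$ belongs to $\mathcal K$, so $D$ is within $2\sigma$ of some $\bar D\in\mathcal N$. For the corresponding $G$, (a) gives
\[
|\pi(GD)-\pi(D_0)|\le2\sigma N^{Ak}+\tfrac12N^{-Ak_3}\le N^{-Ak_3}.
\]
Both $GD$ and $D_0$ are images of disks under $F_e$. By (c), $\dist(GD,D_0)\le\zeta$.
\end{proof}

%------------------------------------------------
\section{Proof of Theorem \ref{t.creation}}\label{s.creation}
%------------------------------------------------

Since $r$ is arbitrary, it is enough to find $\varphi$ which tends to the identity in the $C^r$ topology as $b\to\infty$.

\subsection{The conservative perturbation}
We work in the chart $\phi_{\xi_*}$, where $m$ is a constant multiple of Lebesgue measure. Consider the triples $(V,t,\theta)$ of the two forms
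\[
(V_a,\ \omega_a,\ N^{-A}),\quad a\in\textstyle\bigcup_{i,j}\cB_i^j,\qquad\qquad (V_\alpha,\ t_\alpha,\ N^{-Ak_1}),\quad\alpha\text{ a gate}.
\]
In both cases $|t|\le\theta^{r+2}$. Each $V_\alpha$ is contained in the set $V_a$ of its first letter, which belongs to $\cA_{l_0+1}$. So by (d) the $\theta/3$-neighborhoods of the sets $V$ are pairwise disjoint.

For each triple take a smooth function $\beta$, equal to $1$ on the $\theta/4$-neighborhood of $V$ and supported in its $\theta/3$-neighborhood, with $\|\beta\|_{C^{r+1}}\le C\theta^{-r-1}$. Let $\Omega$ be the standard volume form. Let $\vartheta$ be an $(n-2)$-form with linear coefficients of size $O(|t|)$ such that $d\vartheta=\iota_t\Omega$. The vector field $X$ defined by $\iota_X\Omega=d(\beta\vartheta)$ is divergence free. It equals $t$ on the $\theta/4$-neighborhood of $V$, and
\[
\|X\|_{C^r}\le C|t|\theta^{-r-1}\le CN^{-A}.
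\]

Let $\varphi$ be the time-one map of the sum of these fields, whose supports are disjoint. It is $C^\infty$, preserves $m$, is supported in $\phi_{\xi_*}(\BB(3))$, and tends to the identity in the $C^r$ topology. On the $\theta/5$-neighborhood of each $V$ it is the translation by $t$. Put $g=f\circ\varphi$.

\begin{lemma}\label{l.real}
Let $G\in\mathcal I$, and suppose that an orbit stays in $\BB(1)$ during all the steps of $G$. Then near each point of this orbit the corresponding step coincides with $g$, read in charts.
\end{lemma}

\begin{proof}
At times which are not multiples of $b$, the point is outside the support of $\varphi$, by Lemma \ref{l.loops}(1). Let $P$ be the point at the beginning of a letter $a$. There are three cases.

If $a$ is the first letter of the gate $\alpha$, then $P+t_\alpha\in V_\alpha$. So $\varphi$ is the translation by $t_\alpha$ near $P$.

If $a\in\cB_i^j$, then $P+\omega_a\in V_a$. So $\varphi$ is the translation by $\omega_a$ near $P$.

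Otherwise $a\in\cA_i$ with $i\ne l_0+1$, and $P\in V_a$. By (d), $P$ is at distance at least $N^{-A}$ from all the sets $V$. So $\varphi$ is the identity near $P$.
\end{proof}

\subsection{Robust intersections}
Let $g'$ be $C^1$-close to $g$, with $b$ now fixed. Let $\beta$ be a cut-off function equal to $1$ on $\BB(1)$ and supported in $\BB(2)$. Replace each step $F$ of each $G\in\mathcal I$, going from a chart $\phi$ to a chart $\phi'$, by
\[
F'=F+\beta\cdot(\phi'^{-1}g'\phi-\phi'^{-1}g\phi).
\]
This is a $\delta$-step, and it tends to $F$ as $g'\to g$. Call $G'$ the resulting composition. By compactness, an orbit which stays in $\BB(1)$ during $G'$ is close to one which does so during $G$. By Lemma \ref{l.real}, it is an orbit of $g'$.

\begin{lemma}\label{l.robust}
There are $\sigma_0>0$ and a $C^1$-neighborhood $\mathcal U$ of $g$ with the following property. Let $\bar D$ be a deep disk with $\dist(\bar D,D_0)\le\zeta$. Let $D$ be a disk within $\sigma_0$ of $\bar D$, and let $g'\in\mathcal U$. Then $\phi_{\xi_*}(D\cap\{|z|\le1/10\})$ meets $W^s_{loc}(\Lambda_{g'})$.
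\end{lemma}

\begin{proof}
By \eqref{e.lip}, we can take $\sigma_0<\sigma$ and $\mathcal U$ so small that:
\begin{enumerate}
\item[(i)] $\dist(G'D',GD')\le\zeta$ for all disks $D'$ and all $G\in\mathcal I$;
\item[(ii)] every image of $D$ under a succession of maps $G'$ is within $\sigma$ of a deep disk.
\end{enumerate}
To see (ii), suppose first that fewer than $k_5$ letters have been applied, and compare with the unperturbed image of $\bar D$. Otherwise, compare with the disk obtained by replacing the last $k_5$ perturbed letters by the unperturbed ones. In both cases only a bounded number of steps is involved.

Put $D^0=D$. By Proposition \ref{p.recurrent}, (i) and (ii), we find inductively $G_j\in\mathcal I$ such that all the disks $D^{j+1}=G_j'D^j$ are within $2\zeta$ of $D_0$.

Let $P_j\in D$ be the point whose image in $D^j$ has $z=0$. By \eqref{e.slabs}, its orbit up to that time lies in $\BB(1)\cap\{|z|\le1/10\}$. A limit point $P\in D$ of the $P_j$ has its whole forward orbit in this set. That orbit is an orbit of $g'$, so $\phi_{\xi_*}(P)\in W^s_{loc}(\Lambda_{g'})$ by the choice of $R$.
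\end{proof}

It remains to find the strong unstable disk required by Definition \ref{d.blender}. Run the last proof with $g'=g$ and $D=D_0$. The disks $D^j$ are then deep and within $\zeta$ of $D_0$. Since $|\pi(D_0)|\le1/5$, their pieces over $\{|z|\le1\}$ lie in $\BB(1)$. By \eqref{e.slabs} and Lemma \ref{l.real}, the backward orbits of these pieces, down to $D_0$, are orbits of $g$.

A subsequence of the pieces converges uniformly to a graph $\hat D$ with Lipschitz constant at most $\tau/2$. It contains a limit point of the forward orbit of $P$, which corresponds to a point $\xi\in\Lambda_g$. The backward $g$-orbits of any two points of $\hat D$ stay in the charts, and their differences always lie in $\cC^u$. This characterizes strong unstable manifolds, so $\phi_{\xi_*}(\hat D)$ is a $u$-disk in $W^{uu}_{loc}(\xi)$.

A disk $C^1$-close to $\hat D$ contains the graph of a map $\gamma'$ over $\{|z|\le3/4\}$. Let $\gamma_j$ be the map whose graph is $D^j$, with $j$ large in the subsequence. Let $\beta$ be a fixed cut-off equal to $1$ on $\{|z|\le1/2\}$ and supported in $\{|z|<3/4\}$. The graph of $\gamma_j+\beta(\gamma'-\gamma_j)$ is a disk of the model within $\sigma_0$ of $D^j$. By Lemma \ref{l.robust}, the graph of $\gamma'$ meets $W^s_{loc}(\Lambda_{g'})$ for all $g'\in\mathcal U$. Hence $\Lambda_g$ is a $d$-dimensional $cu$-blender. \qed

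%------------------------------------------------
\section{Proof of Theorem \ref{t.necessity}}\label{s.necessity}
%------------------------------------------------

\subsection{The weak inequality}
Let $D\subset W^{uu}_{loc}(\xi)$ be as in Definition \ref{d.blender}. Fix a small $\delta$, take $R$ and $\rho$ from Lemma \ref{l.charts}, and let $\rho'$ be much smaller than both.

Replace $\xi$ and $D$ by a high backward iterate. Then $D$ is as small as we wish, and in the chart $\phi_\xi$ it is a piece of a disk $\bar D$ of the model. For every $t$ in some ball $B\subset\R^d$, the translate $D+t$ contains a point $P_t$ whose forward orbit stays in a small isolating neighborhood of $\Lambda$. Since $P_t$ is very close to $\xi$, we may apply the shadowing lemma to the backward orbit of $\xi$ followed by the forward orbit of $P_t$. So the forward orbit of $P_t$ stays $\rho'$-close to that of a point of $\Lambda$.

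Let $Y_j\subset\Lambda$ be a maximal $(j+1,\rho')$-separated set. Each $P_t$ follows some $a\in Y_j$ within $2\rho'$ up to time $j$. Let $G_a$ be the composition of the steps along $\xi,f(a),\dots,f^j(a)$. The orbit of $P_t$ stays in $\BB(1)$ in these charts, so $|\pi(G_a(\bar D+t))|\le3/2$. Lemma \ref{l.jac} now gives
\[
\Leb(B)\le Ce^{2d\delta j}\sum_{a\in Y_j}\prod_{i=0}^{j}\Jac^c(f^i(a))^{-1},
\]
with $C$ independent of $j$. By the variational principle, $P^c(\Lambda)\ge-2d\delta$. Since $\delta$ is arbitrary, $P^c(\Lambda)\ge0$.

\subsection{The strict inequality}
Being a blender is an open property. So the second assertion of Theorem \ref{t.necessity} follows from the first and from the next lemma.

\begin{lemma}\label{l.move}
Let $f$ be $C^2$, and let $\Lambda$ be a horseshoe with a $d$-splitting. There is a smooth flow $X^t$ preserving $m$ such that, for small $t\neq0$, the difference $P^c(\Lambda)-P^c(\Lambda_{f\circ X^t})$ is nonzero and has the sign of $t$.
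\end{lemma}

\begin{proof}
We use the coordinates of Section \ref{s.model} near $\Lambda$. Let $H(\xi)$ be the traceless matrix equal to $\mathrm{Id}$ on $E^c_\xi\oplus E_\xi^{uu}$ and to $-\frac{u+d}s\mathrm{Id}$ on $E^s_\xi$. Split $\Lambda$ into disjoint compact pieces of diameter at most $\theta$, and pick a point $\xi_i$ in each. Cutting off primitives as in Section \ref{s.creation}, we get a smooth divergence-free field $X$ equal to $v\mapsto H(\xi_i)(v-\xi_i)$ near the $i$-th piece.

Put $f_t=f\circ X^t$, and let $\Phi_t$ be the conjugacy from $\Lambda$ to its continuation. Below, $C$ is independent of $\theta$, and $t$ is small depending on $\theta$. Orbits in $\Lambda$ are $C\theta|t|$-pseudo-orbits of $f_t$, so $|\Phi_t-\mathrm{id}|\le C\theta|t|$. As $Df$ is Lipschitz and $H$ is continuous,
\[
\|Df_t(\Phi_t\xi)-Df(\xi)e^{tH(\xi)}\|\le\epsilon(\theta)|t|,\qquad\text{where }\epsilon(\theta)\to0\text{ as }\theta\to0 .
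\]

The cocycle $Df\,e^{tH}$ preserves the splitting, and its central Jacobian is $e^{dt}\Jac^c$. The bundles of a dominated splitting are fixed points of contracting graph transforms. They therefore depend in a Lipschitz way on the cocycle, in the uniform norm. So for every invariant measure $\mu$ on $\Lambda$,
\[
\Big|\int\log\Jac^c_{f_t}\,d(\Phi_{t*}\mu)-\int\log\Jac^c_f\,d\mu-td\,\Big|\le C\epsilon(\theta)|t| .
\]
The conjugacy preserves entropy. It suffices to take $\theta$ with $C\epsilon(\theta)<d$.
\end{proof}

\begin{remark}
Lemma \ref{l.move} also settles the borderline case. For a $C^2$ diffeomorphism, the conclusion of Theorem \ref{t.creation} holds \emph{if and only if} $P^c(\Lambda)\ge0$. If $P^c(\Lambda)=0$, first compose with $X^t$ for a small $t<0$. If $P^c(\Lambda)<0$, the same is true for all $C^1$-close diffeomorphisms, and Theorem \ref{t.necessity} applies.
\end{remark}

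%------------------------------------------------
\section{Proof of Theorem \ref{main} and of its corollaries}\label{s.main}
%------------------------------------------------

Let $\mu$ be an ergodic hyperbolic measure of positive entropy, and let $\eps>0$. Apply Theorem \ref{t.katok} and then Theorem \ref{t.diag}. The second horseshoe lies in the continuation of the first, by local maximality, and the estimates of Theorem \ref{t.katok} persist there.

We obtain a conservative $g$, arbitrarily $C^r$-close to $f$, with a horseshoe $\Gamma$ which is $\eps$-close to the support of $\mu$ and has a dominated splitting into lines. Its entropy exceeds $h(\mu)-\eps$, and the exponents of all its ergodic measures are within $\eps$ of those of $\mu$. Using the measure of maximal entropy we get, for every $d$ smaller than the index,
\begin{equation}\label{e.final}
P^c(\Gamma)\ge h(\mu)-(\chi_1+\dots+\chi_d)-(d+1)\eps .
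\end{equation}

\subsection{Proof of Theorem \ref{main}}
Let $\mu$ be given by $(E_d)$, and let $\Lambda\ni p$ be the horseshoe that carries it. For small $\eps$ we have $\Gamma\subset\Lambda_g$, and $P^c(\Gamma)>0$ by \eqref{e.final}. Theorem \ref{t.creation} turns $\Gamma$ into a $d$-dimensional $cu$-blender by a $C^r$-small conservative perturbation. This blender lies in the continuation of $\Lambda$, which proves (1).

Part (2) follows from Theorem \ref{t.necessity} and the definition of $P^c$. \qed

\subsection{Proof of Corollary \ref{cor.super}}
By Pesin theory \cite{P}, volume has a hyperbolic ergodic component $\mu$ of positive measure. Its entropy equals the sum of all its positive exponents, both for $f$ and for $f^{-1}$. For small $\eps$, \eqref{e.final} shows that the central pressure of $\Gamma$ is positive for every $d$ smaller than the index. The same holds for $g^{-1}$.

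Positivity of the pressure and the blender property are both open. So we may apply Theorem \ref{t.creation} successively to each $d$, for the map and for its inverse. \qed

\subsection{Proof of Corollary \ref{cor.erg}}
We follow the scheme of \cite{RHRHTU2,ACW}. Let $E^{ss}\subset E^-$ and $E^{uu}\subset E^+$ be the strong bundles of $f$. Corollary \ref{cor.super} gives $g$, arbitrarily $C^r$-close to $f$, with a horseshoe $\Gamma$ of index $\dim E^+$. It is a $cu$-blender of dimension $\dim E^+-\dim E^{uu}$ and a $cs$-blender of dimension $\dim E^--\dim E^{ss}$. If one of these numbers is zero, transversality plays the role of the corresponding blender.

Let $g'$ be a conservative $C^2$ diffeomorphism $C^1$-close to $g$, and let $p\in\Gamma_{g'}$ be periodic. Let $Z^+$ be the set where all exponents along $E^+$ are positive, and $Z^-$ the set where all exponents along $E^-$ are negative. By domination, $Z^+\cup Z^-$ has full volume. The integral of the smallest exponent along $E^+$ equals
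\[
\sup_j\frac1j\int\log\|(Dg'^j|_{E^+})^{-1}\|^{-1}\,dm .
\]
It is lower semicontinuous in the diffeomorphism and positive at $f$. Hence $m(Z^+)>0$, and likewise $m(Z^-)>0$.

By Theorem \ref{t.brin}, almost every point of $Z^+$ has an iterate close to the point $\xi$ of Definition \ref{d.blender}. The strong unstable leaf of that iterate meets $W^s(\Gamma_{g'})$. The Pesin unstable manifold contains this leaf, and its tangent space contains $E^+$. The stable manifolds of $\Gamma_{g'}$ are tangent to $E^-$. So the Pesin unstable manifold meets $W^s(\Gamma_{g'})$ transversely, and hence it meets the stable manifold of the orbit of $p$ transversely.

Thus $Z^+\subset\Lambda^u(p)$ and, symmetrically, $Z^-\subset\Lambda^s(p)$, up to null sets. By Theorem \ref{t.criterion}, $g'$ is ergodic. Therefore $g$ is stably ergodic. \qed

\end{document}
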